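\documentclass{article}

\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newtheorem{defn}{Definition}
\newtheorem{rmk}{Remark}

\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title{An Exact Superposition Formula for Metrics of Constant Positive Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The purpose of this paper is to show that in dimensions $3$, $4$ and $6$ every singular Yamabe metric of positive scalar curvature on the sphere is an exact superposition of round spheres, and to use this fact to study the whole moduli space of such metrics.

Let $g_0$ be the round metric on $S^n$, $n \geq 3$, and put
$$a = \frac{n-2}{2}, \qquad m = \frac{n+2}{n-2}.$$
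The metric $g = u^{2/a} g_0$ has scalar curvature $n(n-1)$ when
\begin{equation} \label{yamabe}
-\Delta_{g_0} u + a(a+1) u = a(a+1) u^m .
\end{equation}
By a {\em weak solution} we mean a nonzero, nonnegative $u \in L^m(S^n)$ which solves (\ref{yamabe}) in the sense of distributions. Its {\em singular set} $\Lambda(u)$ consists of the points near which $u$ is unbounded; elsewhere $u$ is smooth and positive. By \cite{SY}, a complete conformal metric of scalar curvature $n(n-1)$ on a domain in $S^n$ is given by a weak solution.

Let $B$ be the open unit ball in $\mathbb{R}^{n+1}$, regarded as the Klein model of hyperbolic space. The round metrics conformal to $g_0$ are given by the {\em bubbles}
$$U_y(x) = \frac{(1-|y|^2)^{a/2}}{(1 - x \cdot y)^a}, \qquad y \in B,$$
and we call $y$ the center of $U_y$. In a gluing construction one adds or patches together known solutions, and then corrects an error which is small only in a degenerate limit. Our main result says that one can add bubbles with no error at all, provided the sum is replaced by an integral, and that every solution arises in this way.

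The exponent $m$ is an integer exactly when $n = 3$, $4$ or $6$. In these dimensions let $d\theta$ be the probability measure on the simplex $\{\theta_j \geq 0,\ \theta_1 + \cdots + \theta_m = 1\}$ with density proportional to $(\theta_1 \cdots \theta_m)^{a-1}$. For a finite positive measure $\mu$ on $\bar B$ define $\D\mu$ by
$$\int f \, d\D\mu = \int f(\theta_1 y_1 + \cdots + \theta_m y_m) \, d\theta \, d\mu(y_1) \cdots d\mu(y_m).$$

\begin{thm} \label{main-thm}
Let $n \in \{3,4,6\}$. For every weak solution $u$ there is exactly one finite positive measure $\mu$ on $B$ such that
\begin{equation} \label{rep}
u(x) = \int_B \frac{d\mu(y)}{(1 - x \cdot y)^a}
\end{equation}
and
\begin{equation} \label{fixed}
(1 - |y|^2)\, \mu = \D\mu .
\end{equation}
Conversely, each nonzero finite positive measure on $B$ satisfying (\ref{fixed}) defines a weak solution by (\ref{rep}). If $\Lambda(u)$ is empty then $\mu$ is a point mass. Otherwise the support of $\mu$ in $\bar B$ contains $\Lambda(u)$ and lies in the convex hull of $\Lambda(u)$.

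If $n = 5$ or $n \geq 7$, a Delaunay metric of small necksize has no representation (\ref{rep}) by a positive measure on the convex hull of its singular set.
\end{thm}

Thus $u = \int U_y \, d\tilde\mu(y)$, where $\tilde\mu = (1-|y|^2)^{-a/2}\mu$. Nothing is assumed about the singular set, the necksizes or the Jacobi operator.

Now let $\Lambda = \{p_1, \dots, p_k\}$, $k \geq 2$, and let $\mathcal{M}_\Lambda$ be the space of complete conformal metrics of scalar curvature $n(n-1)$ on $S^n \backslash \Lambda$, with the topology of smooth convergence on compact sets. By \cite{CGS} this is the set of weak solutions with $\Lambda(u) = \Lambda$. In section \ref{coords} we will see that $\mu$ splits canonically into $k$ pieces, one for each end. Their masses $b(u) = (b_1, \dots, b_k)$ are globally defined parameters, and we determine their range exactly.

\begin{thm} \label{moduli-thm}
Let $n \in \{3,4,6\}$ and let $\Lambda \subset S^n$ be any set of $k \geq 2$ points. Then $b$ is a continuous, proper map from $\mathcal{M}_\Lambda$ onto the bounded open convex set
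$$\mathcal{C}_\Lambda = \Big\{ b \in (0,\infty)^k : \Big( \sum_i b_i \Big)^{\frac{2n}{n-2}} < \sum_{i<j} b_i b_j |p_i - p_j|^2 \Big\}.$$
Moreover, each compact convex subset of $\mathcal{C}_\Lambda$ is the image of a compact connected family of metrics.
\end{thm}

When $k=3$ the parameters $b$ amount to the value and gradient of $u$ at one point (see remark \ref{three}). We do not prove that $b$ is injective, so theorem \ref{moduli-thm} is the existence and compactness half of a classification.

Formula (\ref{rep}) forces $u$ to satisfy convexity inequalities. Our last result is an inequality of this kind which holds in every dimension, with a different proof. It contains a sharp Schwarz lemma for positive scalar curvature.

\begin{thm} \label{schwarz-thm}
Let $n \geq 3$ and let $g$ be a complete conformal metric of scalar curvature $n(n-1)$ on a domain $\Omega \neq S^n$. Let $D$ be a round ball with $\bar D \subset \Omega$, let $g_D$ be its complete conformal metric of sectional curvature $-1$, and write $g = W^{-2} g_D$. Then, with respect to $g_D$,
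$$\nabla^2 W < W g_D \qquad \mbox{and} \qquad W^2 - |\nabla W|^2 > 1 .$$
In particular $g \leq g_{KP}$, where $g_{KP} = \inf_D g_D$ is the Kulkarni--Pinkall metric of $\Omega$ {\rm \cite{KP}}. The constant $1$ in this comparison is optimal.
\end{thm}

We now compare these results with earlier work. Schoen \cite{S1} proved that $\mathcal{M}_\Lambda$ is nonempty. Further examples come from the gluing constructions of Mazzeo and Pacard \cite{MP} and of Ratzkin \cite{R}, and Li and Zhang \cite{LZ} have recently treated closed singular sets of dimension less than $(n-2)/2$. All these constructions are perturbative. Mazzeo, Pollack and Uhlenbeck \cite{MPU} showed that $\mathcal{M}_\Lambda$ is locally a real analytic variety of formal dimension $k$, and Han, Hung and Wu \cite{HHW} parameterize solutions near a single puncture. Pollack \cite{P} proved compactness when the necksizes are bounded below, which is the closest antecedent of the properness in theorem \ref{moduli-thm}. Ratzkin ends \cite{R} by asking about the global structure of $\mathcal{M}_\Lambda$, with the classification of triunduloids in \cite{GKS} as a model, and theorem \ref{moduli-thm} is directed at this question. The estimate $g \leq C(n) g_{KP}$ is a form of Schoen's a priori bound (see \cite{P}), which is proved by a blow-up argument and gives no value for the constant.

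The proof of theorem \ref{main-thm} uses neither moving planes nor blow-up. Nevertheless, when $\Lambda(u)$ has at most two points it recovers, in these three dimensions, the global Liouville and radial symmetry theorems of Caffarelli, Gidas and Spruck \cite{CGS}.

Several ingredients are borrowed. The identity behind $\D$ is the Feynman parameter formula. Its use in conformal integrals goes back to Symanzik \cite{Sy}, and representations built from it order by order in perturbation theory go back to Nakanishi \cite{N}. Radial solutions of certain other semilinear equations have been written as mixtures of Gaussians by means of Bernstein's theorem \cite{CZZ, CW}. The averaging operator in section \ref{lin_anal} is modeled on size-biasing for branching processes, and the proof of theorem \ref{schwarz-thm} follows the constant rank method of Caffarelli and Friedman \cite{CF}.

After fixing notation we treat the Delaunay metrics in section \ref{delaunay}. We construct $\mu$ in section \ref{measure}, and in section \ref{lin_anal} we locate its support and prove it is unique. Theorems \ref{moduli-thm} and \ref{schwarz-thm} are proved in sections \ref{nonlin} and \ref{concave}.

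\section{Notation}

Measures on $\bar B$ carry the weak-$*$ topology, in which closed bounded sets are compact and metrizable.

\subsection{Notation for the Ball}

For $x, y \in \bar B$ put $\ell(x,y) = 1 - x \cdot y$ and $q(y) = 1 - |y|^2$. We will often use
\begin{equation} \label{elem}
2\ell(x,y) \geq |x-y|^2, \qquad 2\ell(rx,y) \geq \ell(x,y) \quad (0 \leq r \leq 1).
\end{equation}
The hyperbolic distance and volume element of $B$ are given by
$$\cosh d(x,y) = \frac{\ell(x,y)}{\sqrt{q(x) q(y)}}, \qquad dv = q(x)^{-a-2} dx .$$
Let $\sigma$ be the rotation invariant measure on $S^n$ with $\int \ell(x,z)^{-a} d\sigma(z) = 1$ for $x \in S^n$, and set
$$P\varphi(x) = \int_{S^n} \ell(x,z)^{-a} \varphi(z) \, d\sigma(z), \qquad x \in \bar B .$$
On the sphere $\ell^{-a}$ is a multiple of the Green's function of the conformal Laplacian. Hence (\ref{yamabe}) is equivalent to $u = P(u^m)$ on $S^n$, and we use this formula to define $u$ at every point.

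By (\ref{elem}) the kernels $\ell(x,\cdot)^{-a}$ are uniformly integrable, so $P\varphi$ is continuous on $\bar B$ if $\varphi$ is bounded. If $\varphi \geq 0$ is integrable, and bounded near a compact set $E \subset S^n$, then
\begin{equation} \label{log}
P\varphi(x) - P\varphi(rx) \leq C (1-r) \log \frac{e}{1-r}, \qquad x \in E, \ 0 \leq r < 1 .
\end{equation}
Indeed $\ell(sx,z) = 1 - s + s|x-z|^2/2$ and $a+1 = n/2$, so the derivative of $P\varphi(sx)$ in $s$ is $O(\log\frac{e}{1-s})$.

Write $P1(x) = \kappa(|x|)$. Since $P1$ is radial and convex, $0 < \kappa(0) \leq \kappa \leq \kappa(1) = 1$. By (\ref{log}),
\begin{equation} \label{kappa}
1 - \kappa(\tanh d) \leq C \sech d .
\end{equation}
Finally, for a finite positive measure $\nu$ put
$$F_\nu(x) = \int \frac{d\nu(y)}{\ell(x,y)^{a}}, \qquad h_\nu(x) = \int \frac{d\nu(y)}{\ell(x,y)^{a+1}}, \qquad h^*_\nu(x) = \int \frac{q(y)\, d\nu(y)}{\ell(x,y)^{a+3}} .$$

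\begin{lemma} \label{kernels}
For $x \in \bar B$ and $y \in B$,
\begin{equation} \label{star}
\int_{S^n} \ell(x,z)^{-a} \ell(z,y)^{-a-2} \, d\sigma(z) = \kappa(\tanh d(x,y)) \, \frac{\ell(x,y)^{-a}}{q(y)},
\end{equation}
where the factor $\kappa$ is $1$ if $x \in S^n$. For finite positive measures $\mu$, $\nu$ on $B$,
\begin{equation} \label{symm}
\int_B h_\mu h^*_\nu \, dx = \int_B h_\nu h^*_\mu \, dx, \qquad \int_B h^*_\mu \, dx < \infty .
\end{equation}
\end{lemma}

{\bf Proof}: As $a(m+1) = n$, the integral $\int U_x U_y^m d\sigma$ is M\"obius invariant, so for $x, y \in B$ it depends only on $d = d(x,y)$. Taking $y = 0$ shows that it equals $\kappa(\tanh d) \sech^a d$. Since $am = a+2$, this is (\ref{star}) for $x \in B$, and the case $x \in S^n$ follows by continuity. Next,
\begin{eqnarray*}
K(y,z) & := & \int_B \ell(x,y)^{-a-1} q(z) \ell(x,z)^{-a-3} dx \\
& = & (q(y)q(z))^{-\frac{a+1}{2}} \int_B \sech^{a+1} d(x,y) \sech^{a+3} d(x,z) \, dv(x).
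\end{eqnarray*}
The last integral depends only on $d(y,z)$, so $K$ is symmetric, and Tonelli's theorem gives the equality in (\ref{symm}). The choice $\nu = \delta_0$ gives $\int_B h_\mu^* \, dx = \int \! \int_B \ell(x,y)^{-a-1} dx \, d\mu(y)$. For $y \in S^n$ the slice $\{x \in B : \ell(x,y) = t\}$ has area $O(t^{a+1})$. So the inner integral is finite for such $y$, and by (\ref{elem}) it is bounded on $\bar B$. \hfill $\blacksquare$

\subsection{Notation for Dirichlet Means}

Here, and in sections \ref{measure} through \ref{nonlin}, $n \in \{3,4,6\}$. For $A_j > 0$ the Feynman parameter formula and its derivative in $A_1$ read
$$\prod_{j=1}^m A_j^{-a} = \int \Big( \sum \theta_j A_j \Big)^{-a-2} d\theta, \qquad
\frac{1}{A_1} \prod_{j=1}^m A_j^{-a} = \int m\theta_1 \Big( \sum \theta_j A_j \Big)^{-a-3} d\theta .$$
To get the first, multiply the formulas $\Gamma(a) A_j^{-a} = \int_0^\infty s_j^{a-1} e^{-s_j A_j} ds_j$ and substitute $s_j = s\theta_j$. By monotone convergence it remains true, with both sides infinite, if some $A_j = 0$.

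Define a measure $\D_\mu \nu$, linear in $\nu$, by
$$\int f \, d\D_\mu\nu = \int f(\theta_1 y_1 + \cdots + \theta_m y_m) \, m\theta_1 \, d\theta \, d\nu(y_1) \, d\mu(y_2) \cdots d\mu(y_m).$$
Both $\D\mu$ and $\D_\mu\nu$ are continuous on bounded sets of positive measures. Symmetrizing in the index $j$ gives
\begin{equation} \label{affine}
\D_\mu(f\mu) = f \, \D\mu \qquad \mbox{for every affine function } f .
\end{equation}
Because $\ell(x,\cdot)$ is affine, the choice $A_j = \ell(x,y_j)$ gives
\begin{equation} \label{power}
\int \ell(x,\cdot)^{-a-2} d\D\mu = F_\mu(x)^m \qquad (x \in \bar B),
\end{equation}
\begin{equation} \label{power2}
\int \ell(x,\cdot)^{-a-3} d\D_\mu\nu = F_\mu(x)^{m-1} h_\nu(x) \qquad (x \in B).
\end{equation}

\begin{defn}
A nonzero finite positive measure $\mu$ on $\bar B$ is {\em reproducing} if $\mu(S^n) = 0$ and $q\mu = \D\mu$.
\end{defn}

For instance, $M\delta_y$ is reproducing exactly when $M^{m-1} = q(y)$, and then $F_{M\delta_y} = U_y$ on $S^n$.

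\section{Delaunay Metrics} \label{delaunay}

In this section we examine the case $\Lambda = \{p, -p\}$, which explains the restriction on the dimension. Put $x \cdot p = \tanh t$ and $v = u \sech^a t$, so that $g = v^{2/a}(dt^2 + g_{S^{n-1}})$. The Delaunay metrics are the positive periodic solutions of
$$v'' - a^2 v + a(a+1) v^m = 0 .$$
They fill the region $v > 0$, $v^{m+1} < v^2 - (v'/a)^2$ of the phase plane. Let $v_\epsilon$ be the one which takes its minimum $\epsilon$, the necksize, at $t = 0$. The bubble with center $(\tanh s)p$ corresponds to $\sech^a(t-s)$. So the next proposition is the last assertion of theorem \ref{main-thm}.

\begin{prop} \label{failure}
Let $n = 5$ or $n \geq 7$. For small $\epsilon$ there is no positive measure $\tilde\mu$ on $\mathbb{R}$ with $v_\epsilon(t) = \int \sech^a(t-s) \, d\tilde\mu(s)$.
\end{prop}

{\bf Proof}: Suppose there is such a measure for each $\epsilon$ in a sequence tending to $0$. Since $\mathrm{Re} \cosh(t + i\tau) = \cosh t \cos\tau$, the function $v_\epsilon$ extends holomorphically to the strip $|\tau| < \pi/2$, with $|v_\epsilon(t+i\tau)| \leq (\cos\tau)^{-a} v_\epsilon(t)$. The ODE shows that $v_\epsilon/\epsilon \to \cosh(at)$ locally uniformly on $\mathbb{R}$, and hence, by Vitali's theorem, in the strip.

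As $a > 1$, the strip contains the simple zero $i\pi/2a$ of the limit. By Hurwitz's theorem $v_\epsilon$ has a simple zero in the strip for small $\epsilon$. The holomorphic function $G = (a^2 v_\epsilon - v_\epsilon'')/(a^2+a)$ equals $v_\epsilon^m$ on $\mathbb{R}$, so $G'/G = m v_\epsilon'/v_\epsilon$ throughout the strip. Comparing residues at the zero shows that $m$ is an integer, a contradiction. \hfill $\blacksquare$

\section{The Representing Measure} \label{measure}

In this section we construct $\mu$. Many measures represent a given solution, and the equation turns each of them into another one. We look for a fixed point of this process.

\begin{prop} \label{existence}
The weak solutions are exactly the restrictions to $S^n$ of the functions $F_\mu$ with $\mu$ reproducing. For such a pair,
\begin{equation} \label{balayage}
P(u^m)(x) = \int \kappa(\tanh d(x,y)) \, \ell(x,y)^{-a} d\mu(y) \leq F_\mu(x), \qquad x \in \bar B .
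\end{equation}
\end{prop}

{\bf Proof}: Let $\mu$ be reproducing and $u = F_\mu|_{S^n}$. By (\ref{power}), $u^m = \int \ell(\cdot,y)^{-a-2} q(y) \, d\mu(y)$, and (\ref{star}) gives (\ref{balayage}). At $x = 0$ this shows $u \in L^m$, and on $S^n$ it says $P(u^m) = u$.

Conversely, let $u$ be a weak solution. Let $\mathcal{S}$ be the set of finite positive measures $\mu$ on $\bar B$ with $F_\mu = u$ almost everywhere on $S^n$, or equivalently with
$$\int P\varphi \, d\mu = \int u \varphi \, d\sigma \qquad \mbox{for all } \varphi \in C(S^n).$$
This set is convex and closed, and it contains $u^m \sigma$. The choice $\varphi = 1$ shows that $\int \kappa(|y|) \, d\mu$ is constant on $\mathcal{S}$, so $\mathcal{S}$ is compact.

Let $\mu \in \mathcal{S}$. By (\ref{star}) with $x = 0$, the integral $\int \ell(z,y)^{-a-2} d\sigma(z)$ equals $\kappa(|y|)/q(y)$ for $y \in B$. It is infinite for $y \in S^n$. Integrating (\ref{power}) over $S^n$ therefore gives
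$$\int \frac{\kappa(|y|)}{q(y)} \, d\D\mu(y) = \int u^m d\sigma < \infty .$$
So $\D\mu(S^n) = 0$, and $T\mu = q^{-1} \D\mu$ is a finite measure on $B$. By (\ref{star}) and (\ref{power}), $F_{T\mu} = P(u^m) = u$ on $S^n$. Hence $T$ maps $\mathcal{S}$ to itself.

To see that $T$ is continuous, suppose $\mu_j \to \mu$ and $T\mu_j \to \nu$ in $\mathcal{S}$. Then $q\nu = \D\mu$, so $\nu$ agrees with $T\mu$ on $B$, and $\nu \geq T\mu$. The positive function $\kappa(|y|)$ has the same integral against both, so $\nu = T\mu$. By the Schauder--Tychonoff theorem $T$ has a fixed point, and this measure is reproducing. \hfill $\blacksquare$

\section{Linear Analysis} \label{lin_anal}

In this section we finish the proof of theorem \ref{main-thm}. Fix a reproducing measure $\mu$, and write $F = F_\mu$ and $u = F|_{S^n}$. By (\ref{elem}), $F$ is bounded near any point outside the support of $\mu$. Thus the support contains $\Lambda(u)$.

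\subsection{A Liouville Lemma}

For a bounded Borel function $f$ we have $|\D_\mu(f\mu)| \leq \sup|f| \, q\mu$. So we can define $\Pi f \in L^\infty(\mu)$ by
$$\D_\mu(f\mu) = (\Pi f) \, q\mu .$$
If we normalize $m\theta_1 \, d\theta \, d\mu(y_1) \cdots d\mu(y_m)$ to be a probability measure and put $Y = \sum \theta_j y_j$, then $\Pi f(Y)$ is the conditional expectation of $f(y_1)$ given $Y$. In particular Jensen's inequality holds for $\Pi$. By (\ref{affine}), $\Pi$ fixes affine functions. Relations between functions in $L^\infty(\mu)$ are understood to hold $\mu$-almost everywhere.

\begin{lemma} \label{liouville}
Suppose $f$ is bounded, $0 \leq f \leq \Pi f$, and $f$ vanishes on a neighborhood of $\Lambda(u)$ in $\bar B$. Then $f$ is constant. If $\Lambda(u) \neq \emptyset$ then $f = 0$.
\end{lemma}

{\bf Proof}: By (\ref{power2}) we have $h^*_\mu = F^{m-1} h_\mu$ and $h^*_{(\Pi f)\mu} = F^{m-1} h_{f\mu}$. Together with (\ref{symm}) this gives
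\begin{equation} \label{green}
\int_B h_\mu h^*_{f\mu} \, dx = \int_B h_{f\mu} h^*_\mu \, dx = \int_B F^{m-1} h_\mu h_{f\mu} \, dx = \int_B h_\mu h^*_{(\Pi f)\mu} \, dx .
\end{equation}
We claim that this quantity is finite. By (\ref{elem}), $h_{f\mu}$ is bounded on an open neighborhood $N$ of $\Lambda(u)$, and $h^*_\mu$ is integrable. So the part of the second integral over $N$ is finite. The integrand is also bounded on compact subsets of $B$. It remains to consider the points $rx$ with $x$ in a compact set $E \subset S^n \backslash \Lambda(u)$. There $F(rx) \leq 2^a u(x)$ is bounded. Since $F(rx)$ is convex in $r$, (\ref{balayage}) and (\ref{log}) give
$$\frac{\partial}{\partial r} F(rx) \leq \frac{F(x) - F(rx)}{1-r} \leq \frac{P(u^m)(x) - P(u^m)(rx)}{1-r} \leq C \log \frac{e}{1-r} .$$
Now $h_\mu = F + (r/a) \, \partial F/\partial r$ and $h_{f\mu} \leq C h_\mu$. So the integrand is $O(\log^2 \frac{e}{1-r})$, which proves the claim.

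Subtracting the first integral in (\ref{green}) from the last, and using $\Pi f - f \geq 0$, we get $\Pi f = f$. Then $f^2 \leq \Pi(f^2)$, so the same argument gives $\Pi(f^2) = f^2$. These two identities say that $(f(y_1) - f(Y))^2$ has expectation zero. Thus $f(y_1) = f(Y)$ almost everywhere for $d\theta \, d\mu(y_1) \cdots d\mu(y_m)$. By symmetry $f(y_2) = f(Y)$ as well. So $f(y_1) = f(y_2)$ for almost every pair, and $f$ is constant. If $\Lambda(u) \neq \emptyset$ then each of its neighborhoods has positive mass, so the constant is $0$. \hfill $\blacksquare$

\subsection{Support and Uniqueness} \label{unique}

\begin{prop} \label{support}
If $\Lambda(u) = \emptyset$ then $\mu$ is a point mass. Otherwise $\mu$ is supported in the convex hull of $\Lambda(u)$.
\end{prop}

{\bf Proof}: In the first case apply lemma \ref{liouville} to the functions $1 + y \cdot e$, $e \in S^n$. In the second case let $l$ be any affine function which is negative on $\Lambda(u)$. Its positive part satisfies $\Pi(l_+) \geq (\Pi l)_+ = l_+$, so $l_+ = 0$ by the lemma. \hfill $\blacksquare$

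\begin{prop} \label{uniqueness}
Two reproducing measures which represent the same weak solution are equal.
\end{prop}

{\bf Proof}: We work with the hyperbolic metric of $B$, for which
$$\Delta \sech^s d = s(s-n) \sech^s d - s(s+1) \sech^{s+2} d .$$
Let $\tilde\mu = q^{-a/2}\mu$. For $s \geq a$ put $\Phi_s(x) = \int \sech^s d(x,y) \, d\tilde\mu(y)$, and write $\Phi = \Phi_a = q^{a/2} F$ and $\Theta = \Phi_{a+1}$. By (\ref{power}), $\Phi_{a+2} = \Phi^m$. The function $\sqrt q$ is concave, so $\Pi \sqrt q \leq \sqrt q$, and (\ref{power2}) with $\nu = \sqrt q \, \mu$ gives $\Phi_{a+3} \geq \Phi^{m-1} \Theta$. With $V = (a+1)(a+2) \Phi^{m-1}$ we obtain
$$\Delta\Phi + a(a+2) \Phi = -a(a+1) \Phi^m, \qquad \Delta\Theta + (a+1)^2 \Theta \leq -V\Theta .$$

Let $\mu'$ be a second reproducing measure for $u$, and let $Z = q^{a/2}(F - F_{\mu'})$. The convexity of $t \mapsto t^m$ gives $\Delta Z + a(a+2) Z \geq -VZ$. Since $(a+1)^2 - a(a+2) = 1$, the quotient $\zeta = Z/\Theta$ satisfies
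$$\Delta\zeta + 2 \nabla \log\Theta \cdot \nabla\zeta \geq \zeta \qquad \mbox{wherever } \zeta \geq 0 .$$
Here $|\nabla \log\Theta| \leq a+1$. Moreover $\zeta$ is bounded above, because (\ref{balayage}) and (\ref{kappa}) give
$$Z \leq q^{a/2} (F - P(u^m)) = \int (1 - \kappa(\tanh d)) \sech^a d \; d\tilde\mu \leq C\Theta .$$
The function $\log\cosh d(0,\cdot)$ is proper, with bounded gradient and Laplacian. For $\eta > 0$, therefore, $\zeta - \eta \log\cosh d(0,\cdot)$ attains its maximum, and $\zeta \leq C\eta$ at that point. Letting $\eta \to 0$ gives $Z \leq 0$, and by symmetry $F = F_{\mu'}$ on $B$. The Taylor coefficients of $F$ at $0$ are nonzero multiples of the moments of $\mu$, so $\mu = \mu'$. \hfill $\blacksquare$

Propositions \ref{failure}, \ref{existence}, \ref{support} and \ref{uniqueness} prove theorem \ref{main-thm}.

\begin{rmk}
By (\ref{power}) and the same argument with moments, (\ref{fixed}) is equivalent to
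$$\Big( \int \sech^a d(x,y) \, d\tilde\mu(y) \Big)^m = \int \sech^{am} d(x,y) \, d\tilde\mu(y), \qquad x \in B .$$
This condition is invariant under hyperbolic isometries. By uniqueness, the map $u \mapsto \tilde\mu$ is M\"obius equivariant. In particular, if a Kleinian group preserves the metric then it preserves $\tilde\mu$.
\end{rmk}

\section{Nonlinear Analysis} \label{nonlin}

We prove theorem \ref{moduli-thm} in two steps. First we define the parameters $b$, and then we solve (\ref{fixed}) with $b$ prescribed. Let $H$ be the convex hull of $\Lambda = \{p_1, \dots, p_k\}$, and for $b \in [0,\infty)^k$ put
$$M = \sum b_i, \qquad Q(b) = M^2 - \Big| \sum b_i p_i \Big|^2 = \sum_{i<j} b_i b_j |p_i - p_j|^2 .$$
Then $\mathcal{C}_\Lambda = \{b \in (0,\infty)^k : M^{m+1} < Q(b)\}$. This set is bounded because $Q \leq M^2$. It is convex because $\sqrt Q$ is concave and $M^{(m+1)/2}$ is convex.

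\subsection{The Global Parameters} \label{coords}

\begin{defn}
Let $\mathcal{N}$ be the set of $k$-tuples $\nu = (\nu_1, \dots, \nu_k)$ of finite positive measures on $H$ such that, with $\mu = \sum \nu_i$,
\begin{equation} \label{split}
\sum_i p_i \nu_i = y \mu, \qquad q\nu_i = \D_\mu \nu_i \quad (i = 1, \dots, k).
\end{equation}
We call $\nu$ a {\em splitting} of $\mu$, and we put $b_i(\nu) = \nu_i(\bar B)$.
\end{defn}

The first condition is an identity of vector valued measures, in which $y$ denotes the position vector. Summing the second over $i$ gives $q\mu = \D\mu$. Hence $M^m = \int q \, d\mu \leq M$, and so $\mathcal{N}$ is compact. Also $\mu(\{p_i\})^m \leq \D\mu(\{p_i\}) = 0$. Since $H \cap S^n = \Lambda$, either $\mu = 0$, or $\mu$ is reproducing and its solution has $\Lambda(u) \subset \Lambda$.

\begin{lemma} \label{splitting}
Let $\mu$ be reproducing, with $\emptyset \neq \Lambda(u) \subset \Lambda$. Then $\mu$ has exactly one splitting, and $\nu_i \neq 0$ if and only if $p_i \in \Lambda(u)$.
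\end{lemma}

{\bf Proof}: By theorem \ref{main-thm}, $\mu$ is supported in $H$. Writing $\nu_i = \omega_i \mu$, we look for functions with
\begin{equation} \label{bary}
\omega_i \geq 0, \qquad \sum \omega_i = 1, \qquad \sum \omega_i(y) p_i = y
\end{equation}
and $\Pi\omega_i = \omega_i$. The barycentric coordinates $\omega^0$ of a triangulation of $H$ with vertices in $\Lambda$ satisfy (\ref{bary}), and $\Pi$ preserves (\ref{bary}). The averages $\omega^N = N^{-1} \sum_{j<N} \Pi^j \omega^0$ satisfy $|\Pi\omega_i^N - \omega_i^N| \leq 1/N$. So any limit point of $\omega^N \mu$ is a splitting.

From (\ref{bary}) we get $\sum_i \omega_i(y) \ell(p_i,p_j) = \ell(y,p_j)$, and therefore
\begin{equation} \label{vertex}
|\omega_i(y) - \delta_{ij}| \leq C |y - p_j| .
\end{equation}
Suppose $\omega$ and $\omega'$ are two splittings and $\eta > 0$. By (\ref{vertex}), lemma \ref{liouville} applies to $(\omega_i - \omega_i' - \eta)_+$. Thus $\omega_i \leq \omega_i'$, and by symmetry they are equal. If $p_i \notin \Lambda(u)$ the lemma applies to $(\omega_i - \eta)_+$, so $\nu_i = 0$. If $p_i \in \Lambda(u)$ then $p_i$ is in the support of $\mu$, and (\ref{vertex}) shows $\nu_i \neq 0$. \hfill $\blacksquare$

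For $u \in \mathcal{M}_\Lambda$ we define $b(u) = b(\nu)$, where $\nu$ is the splitting of the reproducing measure of $u$.

\begin{prop} \label{proper}
The map $\nu \mapsto F_\mu|_{S^n \backslash \Lambda}$ is a homeomorphism from $\{\nu \in \mathcal{N} : b(\nu) \in \mathcal{C}_\Lambda\}$ to $\mathcal{M}_\Lambda$. Consequently $b : \mathcal{M}_\Lambda \to \mathcal{C}_\Lambda$ is continuous and proper.
\end{prop}

{\bf Proof}: Let $0 \neq \nu \in \mathcal{N}$. The measure $\mu$ has mass $M$ and barycenter $\bar y = \sum b_i p_i / M$. Since $q$ is strictly concave,
$$M^{m+1} = M \int q \, d\mu \leq M^2 q(\bar y) = Q(b),$$
with equality exactly when $\mu$ is a point mass, that is, when $\Lambda(u) = \emptyset$. By lemma \ref{splitting}, then, $b(\nu) \in \mathcal{C}_\Lambda$ if and only if $\Lambda(u) = \Lambda$. So the map in the statement is a bijection, by theorem \ref{main-thm} and lemma \ref{splitting}.

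This map is the restriction of a continuous map from the compact space $\mathcal{N}$ to $C^\infty(S^n \backslash \Lambda)$, and its domain is the full preimage of $\mathcal{M}_\Lambda$. Hence it is a closed map, and a homeomorphism. The last statement follows because $b$ is continuous on $\mathcal{N}$. \hfill $\blacksquare$

\begin{rmk} \label{three}
Suppose $x_0 \in S^n$ is orthogonal to all the $p_i$. Then (\ref{rep}) gives
$$u(x_0) = \sum b_i, \qquad \nabla u(x_0) = a \sum b_i p_i .$$
If $k = 3$ there is always such a point, and the $p_i$ are affinely independent. So theorem \ref{moduli-thm} says exactly which $1$-jets at $x_0$ belong to three-ended metrics. If $\Lambda = \{p,-p\}$ then $v(0) = b_1 + b_2$ and $v'(0) = a(b_1 - b_2)$, and $\mathcal{C}_\Lambda$ is the region of the phase plane described in section \ref{delaunay}.
\end{rmk}

\subsection{Solving with Prescribed Parameters}

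We use Browder's fixed point theorem with a parameter \cite{Br}. It states that if $\mathcal{K}$ is a nonempty compact convex subset of a locally convex space and $T : [0,1] \times \mathcal{K} \to \mathcal{K}$ is continuous, then $\{(t,\nu) : T(t,\nu) = \nu\}$ has a connected component which projects onto $[0,1]$. Together with proposition \ref{proper}, the following result proves theorem \ref{moduli-thm}.

\begin{prop}
Every nonempty compact convex set $E \subset \mathcal{C}_\Lambda$ is the image under $b$ of a compact connected subset of $\mathcal{N}$.
\end{prop}

{\bf Proof}: Choose a continuous map $\beta$ from $[0,1]$ onto $E$. We move the punctures slightly into the ball and place sources there. For $0 < r < 1$ let $\mathcal{K}_r$ be the set of $k$-tuples of positive measures on $rH$ such that
$$b(\nu) \in E, \qquad \sum r p_i \nu_i = y\mu, \quad \mbox{where } \mu = \sum \nu_i .$$
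This set is compact and convex, and it contains $(\beta_i(0) \delta_{rp_i})_i$. Notice $q \geq 1 - r^2$ on $rH$. For $(t,\nu) \in [0,1] \times \mathcal{K}_r$ put
$$\gamma_i = \int q^{-1} d\D_\mu\nu_i > 0, \qquad \tau = \min\Big\{ 1, \frac{\beta_1(t)}{\gamma_1}, \dots, \frac{\beta_k(t)}{\gamma_k} \Big\}, \qquad \alpha_i = \beta_i(t) - \tau\gamma_i \geq 0,$$
and define
$$T(t,\nu)_i = \tau q^{-1} \D_\mu\nu_i + \alpha_i \delta_{rp_i} .$$
The map $T$ is continuous, $b(T(t,\nu)) = \beta(t)$, and by (\ref{affine}) $T$ takes values in $\mathcal{K}_r$.

We claim that $\tau = 1$ at every fixed point. If not, some $\alpha_i$ vanishes. Put $\rho = \sum_j \alpha_j \delta_{rp_j}$. By (\ref{power2}),
$$h^*_{\nu_i} = \tau F_\mu^{m-1} h_{\nu_i}, \qquad h^*_\mu = \tau F_\mu^{m-1} h_\mu + h^*_\rho .$$
All these functions are bounded on $B$, so (\ref{symm}) gives $\int_B h_{\nu_i} h^*_\rho \, dx = 0$. As $\nu_i \neq 0$, we conclude that $\rho = 0$. Then $\tau^{1/(m-1)}\mu$ is a reproducing measure with compact support in $B$. By proposition \ref{support} it is a point mass, necessarily at $r\bar y$, where $\bar y = \sum b_i p_i/M$ and $b = \beta(t)$. Therefore
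$$M^{m-1} > \tau M^{m-1} = q(r\bar y) \geq q(\bar y) = Q(b)/M^2,$$
which contradicts $b \in \mathcal{C}_\Lambda$. This proves the claim.

By Browder's theorem there is a compact connected set $\Gamma_r \subset \mathcal{K}_r$, with $b(\Gamma_r) = E$, whose elements satisfy
$$q\nu_i = \D_\mu\nu_i + (1 - r^2) \alpha_i \delta_{rp_i}, \qquad 0 \leq \alpha_i \leq 1 .$$
All the $\Gamma_r$ lie in one compact metrizable space of $k$-tuples of measures on $\bar B$. Along some sequence $r \to 1$ they converge in the Hausdorff distance to a compact connected set $\Gamma$, and $b(\Gamma) = E$. The elements of $\Gamma$ are supported in $H$ and satisfy (\ref{split}), so $\Gamma \subset \mathcal{N}$. \hfill $\blacksquare$

\section{The Schwarz Lemma} \label{concave}

In this section $n \geq 3$ is arbitrary. We prove a constant rank lemma, and then deduce theorem \ref{schwarz-thm} by expanding the ball.

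\subsection{A Preliminary Lemma}

If $g_D$ has curvature $-1$, then $A = W g_D - \nabla^2 W$ is a Codazzi tensor. The metric $W^{-2} g_D$ has scalar curvature $n(n-1)$ exactly when
\begin{equation} \label{trace}
2 W \tr A = n (W^2 - |\nabla W|^2 - 1).
\end{equation}

\begin{lemma} \label{rank}
Suppose $W > 0$ solves (\ref{trace}) on $D$ and $A \geq 0$. Then the least eigenvalue $\lambda$ of $A$ is either everywhere positive or identically zero.
\end{lemma}

{\bf Proof}: Fix $x \in D$ and an orthonormal eigenbasis $e_1, \dots, e_n$ of $A$ at $x$, with $A_{11} = \lambda$. Put $S = \tr A$ and $t = W_1(x)/W(x)$. Extend $e_1$ to a unit vector field $e$ such that, at $x$, $\nabla_1 e = 0$ and $\nabla_j e = t e_j$ for $j \geq 2$. The smooth function $f = A(e,e)$ satisfies $f \geq \lambda$, with equality at $x$, and $f_j = \nabla_j A_{11}$ at $x$. We compute at $x$, and write $\equiv$ for equality up to an error at most $C(f + |\nabla f|)$, with $C$ locally bounded in $x$.

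Differentiating (\ref{trace}) gives $d(WS) = n A(\nabla W, \cdot)$, so $S_1 \equiv -tS$. Differentiating again and using the Codazzi equation,
$$W S_{11} + 2 W_1 S_1 + (W - \lambda) S = n \nabla W \cdot \nabla f + n\lambda (W - \lambda),$$
so $S_{11} \equiv (2t^2 - 1) S$. Simons' identity for a Codazzi tensor in curvature $-1$ now gives
$$(\Delta A)_{11} = S_{11} + S - n\lambda \equiv 2t^2 S .$$
Finally, $\sum_{j \geq 2} \nabla_j A_{1j} = S_1 - f_1$ and $\langle \Delta e, e \rangle = -(n-1)t^2$. Hence
$$\Delta f = (\Delta A)_{11} + 4t (S_1 - f_1) + 2t^2 (S - n\lambda) \equiv 2t^2 S - 4t^2 S + 2t^2 S = 0 .$$
Thus $\lambda \geq 0$ satisfies $\Delta\lambda \leq C(\lambda + |\nabla\lambda|)$ in the barrier sense, and the strong maximum principle in Calabi's form \cite{C} finishes the proof. \hfill $\blacksquare$

\subsection{The Comparison}

We now prove theorem \ref{schwarz-thm}. We need Schoen's convexity theorem (\cite{S2}; see also \cite{P}): for $g$ and $\Omega$ as in theorem \ref{schwarz-thm}, every round ball with closure in $\Omega$ has convex boundary with respect to $g$.

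This convexity is strict. To see this, send a boundary point to infinity, so that the ball is $\{x_n > 0\}$ and $g = v^{2/a}|dx|^2$. Schoen's theorem for the parallel half-spaces gives $\partial_n v \leq 0$ on $\{x_n > -\eta\}$ for some $\eta > 0$. The function $\partial_n v$ solves the linearized equation, and it is not identically zero since $v \to 0$ at infinity. So $\partial_n v < 0$. This is strict convexity away from the chosen point, which was arbitrary.

Now choose Euclidean coordinates in which $D = \{|x| < 1\}$, and write $g = w^{-2}|dx|^2$. For $0 < R \leq 1$ the hyperbolic metric of $\{|x| < R\}$ is $\rho^{-2}|dx|^2$, where $\rho = (R^2 - |x|^2)/2R$. On this ball $W = w/\rho$, and the Euclidean matrix of the corresponding tensor $A_R$ is given by
\begin{equation} \label{euclid}
R \rho^2 (A_R)_{ij} = (w - x \cdot \nabla w) \, \delta_{ij} - \frac{R^2 - |x|^2}{2} \, \partial_i \partial_j w .
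\end{equation}
The right side is continuous on $\{|x| \leq R \leq 1\}$, and it is positive definite for small $R$. It is also positive definite when $|x| = R$, because $w - x \cdot \nabla w > 0$ is the strict convexity of that sphere.

If (\ref{euclid}) were not always positive definite, there would be a least $R$ for which it has a zero eigenvalue somewhere. For this $R$ we would have $A_R \geq 0$, with $\lambda = 0$ at an interior point and $\lambda > 0$ near the boundary. This contradicts lemma \ref{rank}. So $A > 0$ on $D$, and (\ref{trace}) gives $W^2 - |\nabla W|^2 > 1$. In particular $W > 1$, so $g < g_D$, and therefore $g \leq g_{KP}$.

On $S^n \backslash \{p,-p\}$ the Kulkarni--Pinkall metric is $dt^2 + g_{S^{n-1}}$. The Delaunay metrics are $v_\epsilon^{2/a} g_{KP}$, and $\max v_\epsilon \to 1$ as $\epsilon \to 0$. So the constant is optimal. \hfill $\blacksquare$

\section{Questions}

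We close with three problems which these methods leave open.

The first is whether $b$ is injective when $k = 3$. By theorem \ref{moduli-thm} this is all that is missing, in dimensions $3$, $4$ and $6$, for $\mathcal{M}_\Lambda$ to be homeomorphic to an open three-ball, like the space of triunduloids in \cite{GKS}. By theorem \ref{main-thm} the question is whether a solution of (\ref{fixed}) on a triangle is determined by its mass and barycenter.

The second concerns necksizes. They are functions on $\mathcal{M}_\Lambda$, but we have no formula for them in terms of $b$. So theorem \ref{moduli-thm} does not decide which necksizes occur together, a question also raised in \cite{R}.

The third is whether theorem \ref{moduli-thm} has a counterpart in the other dimensions. Proposition \ref{failure} rules out our proof. However, for $k = 3$ the formulas in remark \ref{three} still make sense, and the second inequality of theorem \ref{schwarz-thm}, on balls exhausting the hemisphere centered at $x_0$, gives the same constraint $M^{m+1} \leq Q(b)$.

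\end{document}
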